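\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\sB}{\mathsf B}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Dom}{Dom}

\title{\sc Strichartz estimates for quantum hard spheres and semi-dispersing billiards with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

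\begin{document}
\maketitle

\begin{abstract}
We consider the Dirichlet Schr\"odinger equation outside convex $C^1$ obstacles which are allowed to intersect, so that the boundary has curved edges and corners of any codimension. Assuming that there is no cusp, we first prove the Euclidean Strichartz estimates on the semiclassical time scale, and Sogge's spectral cluster estimates, both with an arbitrarily small loss. As an application, we obtain all non-endpoint global-in-time Strichartz estimates, with an arbitrarily small loss of derivatives, for any number of hard spheres in dimension at least three. These results follow from a bound on the variation of the solution relative to the free evolution. The proof uses no parametrix. It combines a smooth perturbation argument, a monotonicity formula for Dirichlet resolvents in moving frames and an induction on scales.
\end{abstract}

\section{Introduction}

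Let $H=-\frac12\Delta$ with Dirichlet condition on an open set $\Omega\subset\R^n$, and let $2/p+n/q=n/2$. If one only knows that $e^{-itH}$ is unitary, a bound for $e^{-itH}f$ in $L^p_tL^q_x$ costs the $2/p$ derivatives of the Sobolev embedding. On $\R^n$ this cost is removed by the {\it Strichartz estimates} \cite{KT}. On a closed manifold it is still removed on the time scale $1/\lambda$ for data of frequency $\lambda$, which leaves a loss of $1/p$ derivatives on a unit interval \cite{BGT}. When there is a boundary, the answer depends on how often a ray can be reflected in a short time.

The domains studied here are the {\it semi-dispersing billiards}, that is, complements of unions of convex sets. The basic example is the configuration space of $N$ hard spheres,
\begin{equation}\label{hard}
\Omega=\{(x_1,\dots,x_N)\in\R^{dN}\ :\ |x_i-x_j|>r_{ij}\ \text{ for all } i<j\}.
\end{equation}
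For $N\ge3$ the excluded cylinders intersect and $\partial\Omega$ has curved edges. For large $N$ there are also corners at which the normals to the walls are linearly dependent. Burago, Ferleger and Kononenko \cite{BFK} proved that the number of collisions of a classical trajectory near a corner is nevertheless uniformly bounded. It is therefore natural to ask whether the quantum evolution disperses like the free one.

If the boundary is smooth and strictly concave, the answer is positive. Ivanovici \cite{Iva} proved the semiclassical Strichartz estimates, and the global ones outside a strictly convex obstacle, by means of the Melrose--Taylor parametrix. See \cite{Gri,SS95} for spectral clusters and the wave equation, \cite{Bla} for an approach through refined local smoothing, and \cite{Laf} for several {\it disjoint} obstacles. For a general smooth boundary, the estimates of \cite{SS07,BSS08,BSS12} involve either a fixed power loss or a smaller range of exponents. If the boundary has corners, the Euclidean exponents have been obtained for planar polygons \cite{BFHM,BMW,BFM}, where one can double the domain and use explicit kernels on flat cones. These methods do not apply near a curved edge, where glancing and diffraction occur together. Finally, for many-body operators, Hong \cite{Hong} proved global Strichartz estimates when the pair interactions are small, which excludes a hard core. To our knowledge the question has remained open for three hard spheres, and even for the exterior of two overlapping balls.

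Our first aim is to answer the local question, up to an arbitrarily small loss, for all semi-dispersing billiards with $C^1$ walls and no cusp. We assume neither strict convexity of the obstacles nor transversality of their intersections.

Our second aim is the global problem for \eqref{hard}. Here the obstacles are unbounded, and a cluster of slow particles can stay together for a long time, so the usual reduction to a compact region is not available. We obtain global-in-time estimates for every $N$ and all radii and masses.

\section{Notation and main results}

Throughout, $n\ge2$, $D=-i\nabla$, and $\|\cdot\|$ and $\ip{\cdot,\cdot}$ are the norm and inner product of $L^2$. Functions on $\Omega$ are extended by zero to $\R^n$. The group $e^{it\Delta/2}$ is always the free one on $\R^n$.

\begin{assumption}\label{ass}
There exist $m\in\mathbb N$, $A,r_0>0$ and a modulus of continuity $\varpi$ with the following property. For each point of $\partial\Omega$ there are orthonormal coordinates $(x',x_n)$ centered at that point, and concave $C^1$ functions $\varphi_1,\dots,\varphi_m$ on $\{|x'|<r_0\}$, not necessarily distinct, such that
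\begin{gather*}
\Omega\cap\{|x|<r_0\}=\{|x|<r_0,\ x_n>\max_j\varphi_j(x')\},\\
|\nabla\varphi_j(0)|\le A,\qquad |\nabla\varphi_j(x')-\nabla\varphi_j(0)|\le\varpi(|x'|).
\end{gather*}
\end{assumption}

\begin{example}
Let $\Omega$ be the complement of finitely many compact convex bodies with $C^1$ boundaries, or a component of it. Suppose that, at each point of $\partial\Omega$, the convex hull of the outer normals to the bodies through this point does not contain $0$. Then Assumption \ref{ass} holds by compactness. It also holds for \eqref{hard}, see Lemma \ref{lem:geom}.
\end{example}

\begin{definition}
We call $(p,q)$ admissible if $2\le p\le\infty$, $2\le q<\infty$ and $2/p+n/q=n/2$.
\end{definition}

\begin{theorem}[Semiclassical Strichartz estimates]\label{thm:local}
Let $\Omega$ satisfy Assumption \ref{ass}. For every admissible $(p,q)$ and $\ep>0$, there is $C>0$ such that
\begin{equation}\label{eq:local}
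\|e^{-itH}1_{[0,\lambda^2]}(H)f\|_{L^p([0,1/\lambda];L^q(\Omega))}\le C\lambda^\ep\|f\|,\qquad\lambda\ge1,\ f\in L^2(\Omega).
\end{equation}
Consequently $\|e^{-itH}f\|_{L^p([0,1];L^q(\Omega))}\le C_s\|(1+H)^{s/2}f\|$ for every $s>1/p$.
\end{theorem}

\begin{theorem}[Spectral cluster estimates]\label{thm:cluster}
Let $\Omega$ satisfy Assumption \ref{ass}. For $2\le q\le\infty$ and $\ep>0$, there is $C>0$ such that
\[
\|1_{[\lambda,\lambda+1]}(\sqrt{2H})f\|_{L^q(\Omega)}\le C\lambda^{\sigma(q)+\ep}\|f\|,\qquad\lambda\ge1,\ f\in L^2(\Omega),
\]
where $\sigma(q)=\max\big\{\frac{n-1}2(\frac12-\frac1q),\ n(\frac12-\frac1q)-\frac12\big\}$.
\end{theorem}

Up to $\ep$, these are the exponents of \cite{BGT} and \cite{Sog} for closed manifolds.

We turn to hard spheres. Given masses $m_i>0$, we equip $\R^{dN}$ with the inner product $\sum m_ix_i\cdot y_i$, so that $\Delta=\sum m_i^{-1}\Delta_{x_i}$ and $n=dN$.

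\begin{theorem}[Global estimates for hard spheres]\label{thm:hard}
Let $d\ge3$, $N\ge2$, and let $\Omega$ be given by \eqref{hard} with arbitrary $r_{ij}>0$. Let $\ep>0$ and $u(t)=e^{-itH}f$ with $f\in\Dom(H^\ep)$.

\smallskip
\noindent{\rm(1)} For every $r>2$ there is $C>0$ such that, for all $f$, all $k$ and all $t_0<\dots<t_k$,
\[
\Big(\sum_{j=1}^k\big\|u(t_j)-e^{i(t_j-t_{j-1})\Delta/2}u(t_{j-1})\big\|^r\Big)^{1/r}\le C\|(1+H)^\ep f\|.
\]
\noindent{\rm(2)} For every admissible $(p,q)$ with $p>2$ there is $C>0$ such that, for all $f$,
\[
\|u\|_{L^p(\R;L^q(\Omega))}\le C\|(1+H)^\ep f\|.
\]
\end{theorem}

\begin{remark}
By (1), a normalized state of energy at most $\lambda^2$ departs from free motion by a fixed amount on only $O(\lambda^\ep)$ disjoint time intervals, for every $\ep>0$. This is a quantum counterpart of the collision bound of \cite{BFK}, which is not used in the proof.

We do not know whether $\ep$ can be removed in these theorems, as it can for a smooth strictly convex obstacle \cite{Iva}. We also leave open the cases $p=2$ and $d=2$ of Theorem \ref{thm:hard}.
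\end{remark}

\begin{remark}
Let us outline the argument. The zero extension of $u$ solves the free equation with source $\frac12\partial_\nu u\,dS$, and we bound the $r$-variation of $e^{-it\Delta/2}u(t)$. Such norms come from \cite{KoTa,HHK} and were used for many-body problems in \cite{Hong}. To have a class of problems stable under Galilean transformations, we let the walls move.

Velocities transversal to some wall spend little time near it. They are handled by an induction on the number of walls, together with the estimate on much shorter time intervals. Velocities almost tangent to all walls are divided into small cells, on each of which a rescaling reproduces the problem at a smaller scale. Decompositions according to the angle with the boundary already appear in \cite{SS07,BSS12,Bla}.

The main difficulty is to sum over the cells. By convexity, an observer who is tangent to the walls at time $t_0$ sees all of them advancing before $t_0$. Hence, in the frame of this observer, the expectation of the Dirichlet resolvent decreases until $t_0$. This bounds the contribution of each cell by a {\it free} resolvent acting on the initial datum, and these can be summed.
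\end{remark}

Section \ref{sec:prelim} introduces the function spaces and the basic identities. Section \ref{sec:pert} contains the perturbation argument, and Section \ref{sec:model} the induction on scales. Theorems \ref{thm:local} and \ref{thm:cluster} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:hard} in Section \ref{sec:hard}. The integrations by parts are collected in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

We fix $r>2$ and a radial $\chi\in C_0^\infty(\R^n;[0,1])$ equal to $1$ for $|\xi|\le10$ and to $0$ for $|\xi|\ge11$. We put $\cL=i\partial_t+\frac12\Delta$, acting on distributions on $\R\times\R^n$.

\subsection{Functions of bounded $r$-variation}

For a function $F$ from an interval $I$ to a Hilbert space, and $s\ge1$, let
\[
\|F\|_{V^s(I)}=\sup_t\|F(t)\|+\sup_{t_0<\dots<t_k}\Big(\sum_j\|F(t_j)-F(t_{j-1})\|^s\Big)^{1/s}.
\]
For $u:I\to L^2(\R^n)$ we write $\|u\|_{V(I)}=\|e^{-it\Delta/2}u(t)\|_{V^r(I)}$. This norm is invariant under rigid motions, Galilean transformations and $L^2$-normalized parabolic scalings. Minkowski's inequality gives
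\begin{equation}\label{V1}
\Big\|\sum_k a_k(D)u_k\Big\|_{V(I)}^2\lesssim\Big\|\sum_k|a_k|^2\Big\|_{L^\infty}\sum_k\|u_k\|^2_{V(I)},
\end{equation}
and the same holds for multiplication operators on $V^r(I;L^2)$. If $I$ is the union of non-overlapping intervals $I_k$, then
\begin{equation}\label{V2}
\|u\|_{V(I)}\lesssim\Big(\sum_k\|u\|_{V(I_k)}^r\Big)^{1/r}\le\Big(\sum_k\|u\|_{V(I_k)}^2\Big)^{1/2},
\end{equation}
since an increment between two different intervals is bounded by two suprema.

We shall use the embedding $V^s\subset U^{s'}$, $s<s'<\infty$, of \cite[Section 2]{HHK}. It says that a continuous $F\in V^s$ is a sum $\sum c_jF_j$, where $\sum|c_j|\lesssim\|F\|_{V^s}$ and each $F_j$ is a step function whose values $y_k$ satisfy $\sum\|y_k\|^{s'}\le1$. With \eqref{V2}, it shows that for bounded operators $S(t)$ from a Hilbert space to $L^2$, and continuous $F$,
\begin{equation}\label{V3}
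\|S(t)F(t)\|_{V(I)}\lesssim\|F\|_{V^2(I)}\sup_{\|y\|=1}\|S(t)y\|_{V(I)}.
\end{equation}
With the free Strichartz estimates, it shows that for continuous $u$ and admissible $(p,q)$,
\begin{equation}\label{V4}
\|u\|_{L^p(I;L^q)}\lesssim\|u\|_{V(I)}\qquad\text{if }p>r.
\end{equation}
Some error terms will only be square integrable, so we also introduce the sum space $X(I)=V(I)+L^2(I\times\R^n)$.

\begin{lemma}\label{lem:sample}
If $|I|\ge1$, then $\|u\|_{V(I)}\lesssim\|u\|_{X(I)}+\|\cL u\|_{L^2(I\times\R^n)}$ for $u\in C(I;L^2)$.
\end{lemma}

\begin{proof}
Write $F=e^{-it\Delta/2}u=F_1+F_2$ with $F_1\in V^r$ and $F_2\in L^2$. Note that $\|F'\|=\|\cL u\|$. Cut $I$ into intervals $I_k$ of length between $1$ and $2$, and choose $s_k\in I_k$ with $\|F_2(s_k)\|\le\|F_2\|_{L^2(I_k)}$. The step function equal to $F_1(s_k)$ on $I_k$ has norm at most $\|F_1\|_{V^r}$. Its difference with $F$ has $V^r(I_k)$ norm $\lesssim\|F_2\|_{L^2(I_k)}+\|F'\|_{L^2(I_k)}$. We conclude by \eqref{V2}.
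\end{proof}

\subsection{Moving domains and Rellich identities}

We denote by $\nu$ the {\it inner} unit normal. Given $A>0$, we consider families $(\Omega_t)_{t\in\R}$ of two types.

\smallskip
\noindent{\bf Type I.} $\Omega_t=\{x_n>\Phi(t,x')\}$, where $\Phi$ is smooth, its derivatives of positive order are bounded, $|\nabla_{x'}\Phi|\le A$ and $1\le\partial_t\Phi\le9$.

\smallskip
\noindent{\bf Type II.} $\Omega_t=\Omega$ is a fixed Lipschitz open set, possibly $\R^n$, with $\Dom(H)\subset H^2(\Omega)$. There is a vector field $Z$ with $\|Z\|_{W^{1,\infty}}\le A$ and $Z\cdot\nu\ge1$ on $\partial\Omega$, and
\begin{equation}\label{typeII}
\|\partial_\nu e^{-itH}f\|^2_{L^2(\R\times\partial\Omega)}\le A\|f\|\,\|\nabla f\|,\qquad f\in\Dom(H).
\end{equation}

In the rest of this section and in Section \ref{sec:pert}, constants depend on the family only through $A$. Let $c$ be the inward normal speed of the boundary. It vanishes for type II, while for type I
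\begin{equation}\label{speed}
c-\xi\cdot\nu=\frac{\partial_t\Phi+\xi'\cdot\nabla_{x'}\Phi-\xi_n}{(1+|\nabla_{x'}\Phi|^2)^{1/2}},\qquad\xi\in\R^n.
\end{equation}
We write $\|h\|_{\Sigma(I)}^2=\int_I\int_{\partial\Omega_t}|h|^2dS\,dt$.

We call $w\in C^1(I;L^2(\R^n))\cap C(I;H^1(\R^n))$ {\it regular} if $w(t)\in H^2\cap H^1_0(\Omega_t)$ with locally bounded norm. Its {\it source} $g$ is the restriction of $\cL w$ to $\Omega_t$. There is a unitary propagator $U(t,s):L^2(\Omega_s)\to L^2(\Omega_t)$ such that $U(t,s)f$ is regular with zero source if $f\in H^2\cap H^1_0(\Omega_s)$. For type I this follows from \cite[Theorem X.70]{RS} after the change of variable $x_n\mapsto x_n-\Phi$. By a {\it solution} we mean a function $U(t,s)f$.

Let $R_{\xi,\theta}(t)$ be the inverse of $\theta^2+|D-\xi|^2$ with Dirichlet condition on $\Omega_t$, and $R=R_{0,1}$. Thus $\|z\|^2_{H^{-1}(\Omega_t)}=\ip{Rz,z}$. The next lemma is proved in Appendix \ref{app}.

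\begin{lemma}\label{lem:id}
One has
\begin{equation}\label{trace}
\|h\|^2_{L^2(\partial\Omega_t)}\lesssim\|h\|\,\|h\|_{H^1(\R^n)},\qquad\|\partial_\nu Rh\|_{L^2(\partial\Omega_t)}\lesssim\|h\|.
\end{equation}
Let $w$ be regular with source $g$, let $v$ be a regular solution, and let $P=\xi\cdot D+b$ with $\xi\in\R^n$, $b\in\R$. Then
\begin{align}
\cL w&=g+\tfrac12\partial_\nu w\,dS,\label{id1}\\
\frac d{dt}\ip{Pw,v}&=\frac12\int_{\partial\Omega_t}(\xi\cdot\nu)\,\partial_\nu w\,\overline{\partial_\nu v}\,dS-i\ip{g,Pv},\label{id2}\\
\frac d{dt}\ip{R_{\xi,\theta}v,v}&=-\int_{\partial\Omega_t}(c-\xi\cdot\nu)\,|\partial_\nu R_{\xi,\theta}v|^2dS,\label{id3}
\end{align}
where in \eqref{id3} we take $\xi=0$ for type II. If $Y(t,x)$ is a real vector field, bounded with all its derivatives, then
\begin{equation}\label{id4}
\begin{aligned}
\frac d{dt}\re\ip{Y\cdot Dv,v}={}&\re\ip{\partial_tY\cdot Dv,v}+\re\sum_{j,k}\ip{(\partial_jY_k)D_jv,D_kv}\\
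&+\frac14\int\nabla\dv Y\cdot\nabla|v|^2dx+\frac12\int_{\partial\Omega_t}(Y\cdot\nu)|\partial_\nu v|^2dS.
\end{aligned}
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:energy}
For every regular solution $v$ and every $s\in\R$,
\begin{align*}
\sup_t\|v(t)\|_{H^{-1}}+\|\partial_\nu Rv\|_{\Sigma(\R)}&\lesssim\|v(s)\|_{H^{-1}},\\
\sup_t\|v(t)\|_{H^1}+\|\partial_\nu v\|_{\Sigma(\R)}&\lesssim\|v(s)\|_{H^1}.
\end{align*}
\end{lemma}

\begin{proof}
For type II, apply \eqref{typeII} to $v$ and $Rv$. For type I, \eqref{speed} and \eqref{id3} show that $\ip{R_{\xi,1}v,v}$ decreases if $\xi=0$ and increases if $\xi=10e_n$. These two quantities are comparable, and $c\gtrsim1$. This gives the first line. The $H^1$ bound follows by duality, and the bound on $\partial_\nu v$ from \eqref{id2} with $P=D_n$.
\end{proof}

Estimates for regular solutions will be extended by density without further comment.

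\section{The boundary as a smooth perturbation}\label{sec:pert}

Lemma \ref{lem:energy} says that $\partial_\nu$ is smooth in the sense of Kato \cite{Kato}. The passage from smoothing to Strichartz estimates goes back to \cite{StTa,RoSc}. As in \cite[Section 4]{BM}, we use Duhamel's formula only in sesquilinear form, here \eqref{id2} and \eqref{id3}. Our purpose is to treat derivatives of a solution as approximate solutions, although they violate the boundary condition.

Fix a family of type I or II and a closed interval $I$ with $|I|\ge1$. Let $B=B(\Omega_\bullet,I)$ be the smallest constant $B\ge1$ such that
\[
\|\chi(D)v\|_{V(I)}\le B\|v(s)\|_{H^1}
\]
for all $s\in I$ and all solutions with $v(s)\in H^1_0(\Omega_s)$. For $z\in C(I;L^2)$ with $z(t)\in L^2(\Omega_t)$, put
\[
[z]_I=\|U(s,t)z(t)\|_{V^2(I;H^{-1}(\Omega_s))},\qquad Kz=\chi(D)(1+|D|^2)Rz.
\]
By Lemma \ref{lem:energy}, the choice of $s\in I$ affects $[z]_I$ only by a constant factor. In $K$, the Fourier multiplier acts on the zero extension of $Rz$.

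\begin{lemma}\label{lem:K}
{\rm(1)} $\|Kz\|_{V(I)}\lesssim B[z]_I$.

\noindent{\rm(2)} If $w\in H^1_0(\Omega_t)$ and $P=\xi\cdot D+b$, then
\[
\|\chi(D)Pw-KPw\|\lesssim(|\xi|+|b|)\|\partial_\nu Rw\|_{L^2(\partial\Omega_t)}.
\]
\end{lemma}

\begin{proof}
(1) By \eqref{V3} we may assume that $z$ is a solution. Polarizing \eqref{id3} and using Lemma \ref{lem:energy}, we find for every solution $v$
\[
\Big|\big[\ip{Rz,v}\big]_{t_1}^{t_2}\Big|\lesssim\|\partial_\nu Rz\|_{\Sigma([t_1,t_2])}\|v(s)\|_{H^{-1}}.
\]
By duality, $U(s,t)Rz(t)$ is continuous in $H^1_0(\Omega_s)$, with $V^2$ norm $\lesssim\|z(s)\|_{H^{-1}}$. Now apply \eqref{V3} with $S(t)=\chi(D)U(t,s)$, and note that $1+|\xi|^2$ is bounded on $\supp\chi$.

(2) Let $\|\phi\|=1$, $h=\chi(D)\phi$ and $k=h-R(1-\Delta)h\in H^2(\Omega_t)$. Then $(1-\Delta)k=0$ in $\Omega_t$. By \eqref{trace}, $k$ and $\nabla k$ are $O(1)$ in $L^2(\partial\Omega_t)$. Since $w=(1-\Delta)Rw$ in $\Omega_t$, Green's formula gives
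\[
\ip{\chi(D)Pw-KPw,\phi}=\int_{\Omega_t}Pw\,\bar k\,dx=\int_{\Omega_t}w\,\overline{Pk}\,dx=\int_{\partial\Omega_t}\partial_\nu Rw\,\overline{Pk}\,dS.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:pert}
Let $w$ be regular with source $g$, and $P=\xi\cdot D+b$ with $|\xi|+|b|\lesssim1$. Set
\[
\cN_I(w)=\|\partial_\nu w\|_{\Sigma(I)}+\|\partial_\nu Rw\|_{\Sigma(I)}+\|g\|_{L^2(I;L^2)}.
\]
Then, for any $s\in I$,
\begin{align}
\|P\chi(D)w\|_{V(I)}&\lesssim B[Pw]_I+\cN_I(w),\label{p1}\\
[Pw]_I&\lesssim\|Pw(s)\|_{H^{-1}}+|\xi|\,\|\partial_\nu w\|_{\Sigma(I)}+\|g\|_{L^1(I;L^2)},\label{p2}\\
\|\partial_\nu Rw\|_{\Sigma(I)}&\lesssim\|w(s)\|+\|g\|_{L^1(I;L^2)}.\label{p3}
\end{align}
\end{proposition}

\begin{proof}
Lemma \ref{lem:K} bounds $\|P\chi(D)w\|_{X(I)}$ by the right hand side of \eqref{p1}. By \eqref{id1} and \eqref{trace}, $\|\cL P\chi(D)w\|_{L^2}\lesssim\cN_I(w)$. So Lemma \ref{lem:sample} gives \eqref{p1}. To get \eqref{p2}, integrate \eqref{id2} over the intervals of a partition and use Lemma \ref{lem:energy} for $v$. Finally \eqref{p3} follows from Duhamel's formula and Lemma \ref{lem:energy}.
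\end{proof}

It is essential that $B$ does not multiply $\cN_I(w)$ in \eqref{p1}.

We need two further lemmas. A {\it partition of unity at scale $M$} is a partition $(\psi_Q)$ indexed by a grid of cubes of side $M$, with $\supp\psi_Q\subset2Q$ and $|\partial^\alpha\psi_Q|\lesssim M^{-|\alpha|}$.

\begin{lemma}\label{lem:space}
Let $(\psi_Q)$ be a partition of unity at scale $M\ge1$, and $I=[0,T]$ with $T\lesssim M$. Every regular solution $u$ satisfies
\[
\|\chi(D)u\|^2_{V(I)}\lesssim\sum_Q\|\chi(D)\psi_Qu\|^2_{V(I)}+\|u(0)\|^2_{H^1}.
\]
\end{lemma}

\begin{proof}
Let $F_Q=e^{-it\Delta/2}\chi(D)\psi_Qu$ and let $Q^*$ be a large fixed dilate of $Q$. By bounded overlap, $\sum1_{Q^*}F_Q$ is controlled by the first term. Take cutoffs $\tilde\psi_Q$ at scale $M$, equal to $1$ near $2Q$ and supported in $3Q$. For $t\in I$, $y\in3Q$ and $x\notin Q^*$, the kernel of $e^{-it\Delta/2}\chi(D)$ and its gradient are $O(|x-y|^{-n-1})$, by non-stationary phase. By Young's inequality,
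\[
S(t):(h_Q)\mapsto\sum_Q(1-1_{Q^*})e^{-it\Delta/2}\chi(D)\tilde\psi_Qh_Q
\]
has norm $O(1/M)$ from $\ell^2(H^{-1}(\R^n))$ to $L^2$. The remainder $\sum(1-1_{Q^*})F_Q$ equals $S(t)(\psi_Qu)_Q$, and its time derivative is $-iS(t)(\cL\psi_Qu)_Q$. By \eqref{id1} and \eqref{trace}, this derivative has norm $\lesssim M^{-1}(\|u\|_{H^1}+\|\partial_\nu u\|_{L^2(\partial\Omega_t)})$. We integrate over $I$ and use Lemma \ref{lem:energy}.
\end{proof}

\begin{lemma}\label{lem:off}
Let $\Omega$ be of type II, $\Lambda,\mu\ge1$ and $\kappa=\max(\Lambda,\mu)$. Let $|\Pi|\le1$ with $\supp\Pi\subset\{|\xi|\le\Lambda\}$. Suppose that the spectral support of $f$ for $\sqrt{2H}$ lies in $[0,\mu]$, at distance $\gtrsim\kappa$ from $\{|\xi|:\xi\in\supp\Pi\}$. Then
\[
\|\Pi(D)e^{-itH}f\|_{V(\R)}\lesssim(\Lambda\mu)^{1/2}\kappa^{-1}\|f\|.
\]
\end{lemma}

\begin{proof}
Let $w=\Pi(D)e^{-itH}f$. By \eqref{id1}, \eqref{trace} and \eqref{typeII}, $\|\cL w\|_{L^2}\lesssim(\Lambda\mu)^{1/2}\|f\|$. The symbol of $\cL$ has modulus $\gtrsim\kappa^2$ on the space-time Fourier support of $w$, so $\|w\|_{L^2}\lesssim\kappa^{-2}\|\cL w\|_{L^2}$. After rescaling, Lemma \ref{lem:sample} gives $\|w\|_{V(\R)}\lesssim\kappa\|w\|_{L^2}+\kappa^{-1}\|\cL w\|_{L^2}$.
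\end{proof}

\section{Estimates near a moving corner}\label{sec:model}

Let $a=(a_1,\dots,a_m)\in(\R^{n-1})^m$ and $0<\eta\le1$. We denote by $\mathcal C(a,\eta)$ the class of type I families defined by $\Phi=\vartheta*\max_j\varphi_j$. Here $\vartheta$ is any smooth probability density supported in $\{|t|\le1,\ |x'|\le1\}$, and the $\varphi_j$ are concave functions of $(t,x')\in\R\times\R^{n-1}$ with
\[
1\le\partial_t\varphi_j\le9,\qquad|\nabla_{x'}\varphi_j-a_j|\le\eta\qquad\text{a.e.}
\]
A concave function given only on an open convex set can be extended, with the same bounds, as the infimum of its tangent planes. For $M\ge1$ we set
\[
\sB(M)=\sup_{\mathcal C(a,\eta)}B(\Omega_\bullet,[0,M]).
\]
This is nondecreasing in $M$ and $\eta$, and $[0,M]$ may be replaced by any translate. By \eqref{id1} and Lemma \ref{lem:energy}, $\sB(M)\lesssim M^{1/2}$.

\begin{theorem}\label{thm:model}
For every $a$ and $\beta>0$ there exist $\eta,C>0$ such that $\sB(M)\le CM^\beta$ for all $M\ge1$.
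\end{theorem}

We argue by induction on $m$. For $m=0$ the domain is $\R^n$ and $\sB\lesssim1$. Let $\sB'(M)$ be the largest of the $m$ quantities obtained by deleting one of the $a_j$. By the induction hypothesis, $\sB'(M)\le CM^\beta$ for small $\eta$.

We use parameters $1\gg\delta\ge\rho\ge\eta$, to be chosen in this order, with $1/\rho\in\mathbb N$. We assume $M\ge\rho^{-3}$ and put
\[
L=\rho M,\qquad J_k=[kL,(k+1)L],\qquad n_j=(-a_j,1).
\]
Sums over $k$ run over $0\le k<1/\rho$. Implicit constants may depend on $n,r,a$, but not on $\delta,\rho,\eta,M$.

\subsection{Reduction to walls with almost uniform speed}

We say that a member of $\mathcal C(a,\eta)$ is {\it uniform} if there are numbers $b_{j,k}\in[1,9]$, nonincreasing in $k\in\mathbb Z$, such that
\begin{equation}\label{unif}
b_{j,k+2}-\rho\le\partial_t\varphi_j\le b_{j,k-2}+\rho\quad\text{a.e. on }(J_{k-1}\cup J_k\cup J_{k+1})\times\R^{n-1}.
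\end{equation}

\begin{lemma}\label{lem:unif}
If $\eta\ll\rho^2$, then $\sB(M)\lesssim\sup B(\Omega_\bullet,[0,M])$, where the supremum is taken over uniform families.
\end{lemma}

\begin{proof}
Take a family in $\mathcal C(a,\eta)$ and a partition of unity at scale $M$. Given $Q$, let $\mathcal B\subset\R^{n-1}$ be a closed ball, with center $y_0$ and radius $O(M)$, containing the $2$-neighborhood of the projection of $2Q$. Define
\[
\varphi^Q_j(t,x')=\max_{y\in\mathcal B}\big\{\varphi_j(t,y)+a_j\cdot(x'-y)-\eta|x'-y|\big\}.
\]
This function is concave, obeys the same bounds as $\varphi_j$, and equals $\varphi_j$ for $x'\in\mathcal B$. Let $b_{j,k}$ be the mean slope of $\varphi_j(\cdot,y_0)$ on $J_k$. For $y\in\mathcal B$, the mean slope of $\varphi_j(\cdot,y)$ on $J_k$ differs from $b_{j,k}$ by $O(\eta M/L)$, hence by at most $\rho$. By concavity in $t$, the bounds \eqref{unif} hold for each $\varphi_j(\cdot,y)$ with $y\in\mathcal B$. They therefore hold for $\varphi_j^Q$.

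If $u$ is a regular solution, then $\psi_Qu$ is regular for the uniform family defined by the $\varphi^Q_j$, with source $g_Q=\frac12[\Delta,\psi_Q]u$. Moreover
\[
\sum_Q\|g_Q\|^2_{L^1([0,M];L^2)}\le M\sum_Q\|g_Q\|^2_{L^2([0,M];L^2)}\lesssim\|u(0)\|_{H^1}^2.
\]
We apply Proposition \ref{prop:pert} with $P=1$ to each $\psi_Qu$, and then Lemma \ref{lem:space}.
\end{proof}

From now on the family is uniform, and $u$ is a regular solution with $u(0)=f$, $\|f\|_{H^1}=1$.

\subsection{Transversal velocities}

\begin{lemma}\label{lem:fast}
Let $P_{j,k}=n_j\cdot D-b_{j,k}$. For each $j$,
\[
\sum_k\|P_{j,k}\chi(D)u\|^2_{V(J_k)}\lesssim\sB(L)^2+\rho^{-1}\sB'(L)^2.
\]
\end{lemma}

\begin{proof}
Write $P_k=P_{j,k}$ and $\sigma_k=b_{j,k-2}-b_{j,k+2}+\rho$. Then $\sum\sigma_k\lesssim1$ and $\sigma_k\ge1/L$. Let $\varphi^\sharp$ be a mollification of $\varphi_j$ over space-time balls of radius $L$, and $h=(x_n-\varphi^\sharp)/L$. We have $|\varphi^\sharp-\varphi_j|\lesssim L$ and $|\nabla^2h|\lesssim L^{-2}$, and $h$ is bounded below on $\Omega_t$. By \eqref{unif},
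\begin{equation}\label{transport}
\|(\partial_th+\nabla h\cdot D)u-L^{-1}P_ku\|\lesssim\sigma_k/L,\qquad t\in J_k.
\end{equation}

Let $\Omega_t'$ be the family obtained by deleting $\varphi_j$. At any $(t,x')$, either $\max_{i\ne j}\varphi_i\ge\varphi_j$ on the region seen by the mollifier, or both boundaries lie below $\varphi_j+O(1)$. Hence $\Omega_t$ and $\Omega'_t$ coincide in $\{h>C_1-2\}$ for a suitable constant $C_1$.

We first bound the time spent near the wall. Let $F=F_0(h)$, where $F_0$ is smooth, nondecreasing and constant near $\pm\infty$, and $F_0'(h)\ge1$ on $\Omega_t\cap\{h\le C_1\}$. By \eqref{id4} with $Y=Fn_j$, and by $\partial_t|u|^2+\dv\re(\bar uDu)=0$,
\[
\frac d{dt}\re\ip{FP_ku,u}=\re\ip{P_ku,(\partial_tF+\nabla F\cdot D)u}+O\big(L^{-2}+\|\partial_\nu u\|^2_{L^2(\partial\Omega_t)}\big).
\]
Insert \eqref{transport}, integrate over $J_k$ and sum. The endpoint terms telescope, up to errors $O(b_{j,k}-b_{j,k+1})$. Since $M\le L^2$, we obtain
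\begin{equation}\label{mor}
\sum_k\mu_k^2\lesssim1,\qquad\text{where }\ \mu_k^2=\frac1L\int_{J_k}\|1_{\{h\le C_1\}}P_ku\|^2dt.
\end{equation}

Next let $\psi=\psi_0(h)$, with $\psi_0$ smooth, equal to $1$ below $C_1-1$ and to $0$ above $C_1$. The source of $\psi u$ is $g=i(\partial_t\psi+\nabla\psi\cdot D)u+\frac12(\Delta\psi)u$. By \eqref{transport},
\[
\|g\|_{L^1(J_k;L^2)}\le L^{1/2}\|g\|_{L^2(J_k;L^2)}\lesssim\mu_k+\sigma_k.
\]
There is also $s\in J_k$ with $\|P_k(\psi u)(s)\|\lesssim\mu_k+\sigma_k$. Proposition \ref{prop:pert} gives
\[
\|P_k\chi(D)\psi u\|_{V(J_k)}\lesssim\sB(L)\big(\mu_k+\sigma_k+\|\partial_\nu u\|_{\Sigma(J_k)}\big)+1.
\]
The function $(1-\psi)u$ is regular for $\Omega_t'$, with source $-g$. The same proposition gives
\[
\|P_k\chi(D)(1-\psi)u\|_{V(J_k)}\lesssim\sB'(L).
\]
We square and sum, using \eqref{mor} and Lemma \ref{lem:energy}.
\end{proof}

Attach to $k$ the label $\ell(k)=(\lfloor b_{j,k}/\delta\rfloor)_j\in\mathbb Z^m$. Each coordinate of $\ell(k)$ is nonincreasing in $k$, so there are $O(1/\delta)$ labels. Call $k$ {\it good} if $\ell(k-2)=\ell(k+2)$. All but $O(1/\delta)$ indices are good. The intervals $J_k\subset[0,M]$ with $k$ good and $\ell(k)=\ell$ form an interval $I_\ell$, and we keep only the labels for which it is nonempty. Set
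\[
S_\ell=\{\xi\in\supp\chi:\ |n_j\cdot\xi-\delta\ell_j|\le2\delta\ \text{ for all }j\}.
\]
If $J_k\subset I_\ell$, then $\sum_j|n_j\cdot\xi-b_{j,k}|^2\ge\delta^2$ on $\supp\chi\setminus S_\ell$. On the intervals which are not good we use the definition of $\sB(L)$. Thus \eqref{V1}, \eqref{V2} and Lemma \ref{lem:fast} give
\begin{equation}\label{split}
\|\chi(D)u\|_{V([0,M])}\lesssim\delta^{-1}\sB(L)+C_{\delta,\rho}\sB'(L)+\Big(\sum_\ell\|1_{S_\ell}(D)\chi(D)u\|^2_{V(I_\ell)}\Big)^{1/2}.
\end{equation}

\subsection{Localization of the tangential momentum}

Let $E$ be the span of the $n_j$, and let $\xi_\perp$ be the projection of $\xi$ on $E^\perp$. Choose finitely many $\omega_i\in C_0^\infty(E^\perp;[0,1])$, supported in boundedly overlapping balls of radius $\delta$, with $\sum\omega_i=1$ for $|\xi_\perp|\le11$. If $E^\perp=\{0\}$ we take the single function $1$, and the next lemma is trivial.

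\begin{lemma}\label{lem:tan}
There are solutions $u_i$ with data $f_i\in H^1_0(\Omega_0)$ such that $\|f_i\|_{H^1}\le C_\delta$ and
\[
\|f_i-\omega_i(D_\perp)f\|\le C_\delta\eta,\qquad\|\chi(D)(u_i-\omega_i(D_\perp)u)\|_{V([0,M])}\le C_\delta(\eta\sB(M)+1).
\]
\end{lemma}

\begin{proof}
All norms are taken on $[0,M]$. For $y\in L^2(\Omega_0)$ let $u_y=U(t,0)y$ and $Ty=Ku_y$. By Lemmas \ref{lem:K} and \ref{lem:energy},
\begin{equation}\label{T}
\|Ty\|_V\lesssim\sB(M)\|y\|,\qquad\|Ty-\chi(D)u_y\|_{L^2_{t,x}}\lesssim\|y\|.
\end{equation}
Let $h\in E^\perp$ and $\zeta=h+\eta|h|e_n$. The vector $(-\nabla_{x'}\Phi,1)$ lies within $\eta$ of the convex hull of the $n_j$, so
\[
0\le(-\nabla_{x'}\Phi,1)\cdot\zeta\le2\eta|h|.
\]
By the lower bound, the translations $\tau_{s\zeta}=e^{-is\zeta\cdot D}$, $s\ge0$, preserve $H^1_0(\Omega_0)$. By the upper bound and \eqref{id2}, the function $z=\zeta\cdot Du_y-u_{\zeta\cdot Dy}$ satisfies $[z]\lesssim\eta|h|\,\|y\|_{H^1}$ for $y\in H^1_0(\Omega_0)$. Both parts of Lemma \ref{lem:K}, together with \eqref{T}, now give
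\[
\|\zeta\cdot D\,Ty-T(\zeta\cdot Dy)\|_X\lesssim|h|(\eta\sB(M)+1)\|y\|_{H^1}.
\]
We use this to integrate the derivative of $s\mapsto\tau_{(1-s)\zeta}T\tau_{s\zeta}f$ over $[0,1]$. Since the symbol of $\tau_\zeta-\tau_h$ is $O(\eta|h|)$ on $\supp\chi$, we obtain
\begin{equation}\label{comm}
\|T\tau_\zeta f-\tau_hTf\|_X\lesssim|h|(\eta\sB(M)+1).
\end{equation}

Write $\omega_i(D_\perp)=\int_{E^\perp}\kappa_i(h)\tau_h\,dh$ with $\kappa_i$ a Schwartz function, and set
\[
f_i=\int_{E^\perp}\kappa_i(h)\,\tau_{h+\eta|h|e_n}f\,dh.
\]
The two bounds on $f_i$ follow from $\|f\|_{H^1}=1$. By \eqref{T} and \eqref{comm}, the last bound holds in $X$. It then holds in $V$ by Lemma \ref{lem:sample}, \eqref{id1} and Lemma \ref{lem:energy}.
\end{proof}

We take $\eta$ small in terms of $\delta$, so that $\sum_i\|f_i\|^2\lesssim1$. Let $S_{\ell,i}=\{\xi\in S_\ell:\xi_\perp\in\supp\omega_i\}$. By \eqref{V1} and Lemma \ref{lem:tan},
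\begin{equation}\label{split2}
\sum_\ell\|1_{S_\ell}(D)\chi(D)u\|^2_{V(I_\ell)}\lesssim\sum_{i,\ell}\|1_{S_{\ell,i}}(D)u_i\|^2_{V(I_\ell)}+C_\delta(\eta\sB(M)+1)^2.
\end{equation}

\subsection{Glancing velocities}

Since the $n_j$ span $E$, every $S_{\ell,i}$ has diameter at most $\theta:=C_a\delta$, where $C_a\ge20$ depends only on $a$. We take $\delta$ so small that $\theta\le1/20$.

\begin{lemma}\label{lem:slow}
For each $i$,
\[
\sum_\ell\|1_{S_{\ell,i}}(D)u_i\|^2_{V(I_\ell)}\lesssim\sB(\theta^2M)^2\|f_i\|^2+C_\delta.
\]
\end{lemma}

\begin{proof}
We discard the labels for which $S_{\ell,i}$ is empty. For the others, choose $\xi_\ell\in S_{\ell,i}$, put $\gamma=\gamma_\ell=\xi_\ell-5\theta e_n$, and let $t_\ell$ be the left endpoint of $I_\ell$. In the frame of velocity $\gamma$, the $j$-th wall rises at the speed
\[
s_j=\partial_t\varphi_j+\gamma'\cdot\nabla_{x'}\varphi_j-\gamma_n=5\theta+(\partial_t\varphi_j-n_j\cdot\xi_\ell)+\xi_\ell'\cdot(\nabla_{x'}\varphi_j-a_j).
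\]
Suppose that $t$ is within distance $L$ of $I_\ell$. By \eqref{unif} and the definition of good indices, the last two terms are at most $4\delta$ and $11\delta$ in modulus. Using also that $\partial_t\varphi_j$ is nonincreasing in $t$, we get
\begin{equation}\label{sj}
4\theta\le s_j\le6\theta\ \text{ within distance $L$ of }I_\ell,\qquad s_j\ge4\theta\ \text{ at all earlier times}.
\end{equation}

Pass to the coordinates $\tilde t=\theta^2(t-t_\ell)$, $\tilde x=\theta(x-(t-t_\ell)\gamma)$. Let $\tilde u$ be the image of $u_i$ under the corresponding unitary Galilean transformation and scaling. The walls remain concave, with the same spatial gradients. By \eqref{sj}, their speeds lie in $[4,6]$ on the image of the $L$-neighborhood of $I_\ell$. The mollifier becomes a density supported in $\{|\tilde t|\le\theta^2,\ |\tilde x'|\le13\theta\}$, up to an additive constant in $\Phi$ which we absorb in the walls. Hence, on the image of $I_\ell$, the new family agrees with a member of $\mathcal C(a,\eta)$.

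The length $\theta^2|I_\ell|$ of this image lies in $[1,\theta^2M]$. Moreover $\chi((\xi-\gamma)/\theta)=1$ on $S_{\ell,i}$. Proposition \ref{prop:pert} with $P=1$ and $g=0$ therefore gives
\begin{align*}
\|1_{S_{\ell,i}}(D)u_i\|^2_{V(I_\ell)}&\lesssim\sB(\theta^2M)^2\|\tilde u(0)\|^2_{H^{-1}}+\|\tilde u(0)\|^2_{H^1}\\
&\le\sB(\theta^2M)^2\,\theta^2\ip{R_{\gamma,\theta}u_i,u_i}(t_\ell)+C_\delta.
\end{align*}

By \eqref{speed} and \eqref{sj}, $c-\gamma\cdot\nu\ge0$ for $t\le t_\ell$. Hence \eqref{id3} yields
\begin{equation}\label{key}
\ip{R_{\gamma,\theta}u_i,u_i}(t_\ell)\le\ip{R_{\gamma,\theta}(0)f_i,f_i}\le\ip{(\theta^2+|D-\gamma|^2)^{-1}f_i,f_i}.
\end{equation}
The last operator is the free resolvent. The second inequality follows from the variational formula for the inverse and the inclusion $H^1_0(\Omega_0)\subset H^1(\R^n)$.

By Plancherel's theorem, it remains to check that
\begin{equation}\label{sum}
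\sup_{\xi}\sum_\ell\frac{\theta^2}{\theta^2+|\xi-\gamma_\ell|^2}\lesssim1.
\end{equation}
List the labels in chronological order. By monotonicity, two labels which are $k$ places apart differ by at least $k/m$ in some coordinate. The corresponding points $\gamma_\ell$ are thus at distance $\gtrsim\delta(k/m-4)$. Given $\xi$, count $k$ from a label $\ell_0$ minimizing $|\xi-\gamma_\ell|$. Since $|\xi-\gamma_\ell|\ge\frac12|\gamma_\ell-\gamma_{\ell_0}|$ and $\theta=C_a\delta$, the sum in \eqref{sum} is $\lesssim\sum_k(1+k)^{-2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:model}}

Combining Lemma \ref{lem:unif}, \eqref{split}, \eqref{split2} and Lemma \ref{lem:slow}, we obtain for $M\ge\rho^{-3}$
\[
\sB(M)\le C\sB(\theta^2M)+C\delta^{-1}\sB(\rho M)+C_\delta\eta\,\sB(M)+C_{\delta,\rho}\sB'(M),
\]
with $C$ independent of $\delta,\rho,\eta$. Choose $\delta$ with $C\theta^{2\beta}\le1/8$, and then $\rho$ with $C\delta^{-1}\rho^\beta\le1/8$. Finally choose $\eta$ so small that $C_\delta\eta\le1/2$, that the previous smallness conditions hold, and that $\sB'(M)=O(M^\beta)$. The finite quantity $S(M)=\sup_{1\le M'\le M}\sB(M')/M'^{\beta}$ then satisfies $S(M)\le\frac12S(M)+C'$, with $C'$ independent of $M$. \hfill$\Box$

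\subsection{Fixed corners}

\begin{corollary}\label{cor:static}
Given $m$, $A$ and $\ep>0$, there exist $\eta_0,C>0$ with the following property. Let $\Omega=\{x_n>\max_{j\le m}\varphi_j(x')\}$, where $\varphi_j$ is concave on $\R^{n-1}$ and $|\nabla\varphi_j-a_j|\le\eta_0$ for some $|a_j|\le A$. Then
\[
\|\chi(D/\Lambda)e^{-itH}f\|_{V([0,1])}\le C\Lambda^\ep\|f\|,\qquad\Lambda\ge1.
\]
\end{corollary}

\begin{proof}
We have $\mathcal C(a',\eta/2)\subset\mathcal C(a,\eta)$ if $|a_j'-a_j|\le\eta/2$ for all $j$. By compactness, $\eta$ and $C$ in Theorem \ref{thm:model} can thus be chosen uniformly for $|a_j|\le A$. We take $\beta=\ep/2$.

First replace $\max\varphi_j$ by a mollification at a scale smaller than $1/(3\Lambda)$. Dilate by $3\Lambda$, and pass to the frame in which the domain moves with velocity $5e_n$. This gives a family in $\mathcal C(a,\eta_0)$, and the support of $\chi(\cdot/\Lambda)$ is mapped into $\{|\xi|\le10\}$. Theorem \ref{thm:model} with $M=9\Lambda^2$ yields
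\[
\|\chi(D/\Lambda)e^{-itH}f\|_{V([0,1])}\lesssim\Lambda^\ep(\|f\|+\Lambda^{-1}\|\nabla f\|).
\]
This handles the spectral part $\sqrt{2H}\le100\Lambda$ of $f$. The smoothed domain is of type II, by \eqref{id2} with $P=D_n$. So Lemma \ref{lem:off} applies to the higher dyadic parts of $f$ and gives the summable factors $(\Lambda/\mu)^{1/2}$.

Now let the mollification scale tend to $0$. After adding small constants to the boundaries, the smoothed domains are contained in $\Omega$ and eventually contain any compact subset of it. Their Dirichlet resolvents converge strongly, hence so do the evolutions at each time. The $V$ norm is lower semicontinuous under pointwise convergence.
\end{proof}

\section{Proofs of the local results}\label{sec:proofs}

Let $\Omega$ satisfy Assumption \ref{ass}, and fix $r>2$ and $\ep>0$. Take a partition of unity $(\psi_Q)$ at a small fixed scale, depending on $r$ and $\ep$. Near each $2Q$ which it meets, $\Omega$ then coincides with $\R^n$ or, after a rigid motion, with a domain as in Corollary \ref{cor:static}. Indeed, we may restrict the $\varphi_j$ to a small ball and extend them by tangent planes.

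Let $\lambda\ge1$, and let $w\in C^1(\R;L^2)\cap C(\R;\Dom(H))$ satisfy $(i\partial_t-H)w=g$. Then $\psi_Qw$ solves the equation in the model domain with source $\psi_Qg+\frac12[\Delta,\psi_Q]w$. Duhamel's formula and Corollary \ref{cor:static} give, for all $\Lambda\ge1$,
\begin{equation}\label{loc}
\Big(\sum_Q\|\chi(D/\Lambda)\psi_Qw\|^2_{V([0,1/\lambda])}\Big)^{1/2}\lesssim\Lambda^\ep\Big(\|w(0)\|+\lambda^{-1}\sup_t\big(\|w(t)\|_{H^1}+\|g(t)\|\big)\Big).
\end{equation}
Since the Dirichlet heat kernel is dominated by the free one, we also have
\begin{equation}\label{bern}
\|e^{-H/\lambda^2}\|_{L^{q_1}\to L^q}\lesssim\lambda^{n(1/q_1-1/q)},\qquad q_1\le q.
\end{equation}

\subsection{Proof of Theorem \ref{thm:local}}

Let $u=e^{-itH}1_{[0,\lambda^2]}(H)f$. The case $p=\infty$ is trivial. For $2<p<\infty$, take $r\in(2,p)$ and $\Lambda=\lambda^{p/(p-2)}$. By bounded overlap and the Sobolev embedding,
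\[
\|u(t)\|_{L^q}\lesssim\Big(\sum_Q\|\psi_Qu(t)\|^2_{L^q}\Big)^{1/2}\lesssim\Big(\sum_Q\|\chi(D/\Lambda)\psi_Qu(t)\|^2_{L^q}\Big)^{1/2}+\Lambda^{\frac2p-1}\|u(t)\|_{H^1}.
\]
The last term is $O(\|f\|)$. Minkowski's inequality, \eqref{V4} and \eqref{loc} give \eqref{eq:local}, since $\ep$ is arbitrary.

For $p=2$, apply this result to $e^{H/\lambda^2}u$ with an admissible pair $(p_1,q_1)$ close to the endpoint. Then use \eqref{bern} and H\"older's inequality in time. The last assertion of the theorem follows by summing over $O(\lambda)$ time intervals, and then over dyadic $\lambda$. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:cluster}}

By interpolation with $q=2$ and by \eqref{bern}, it suffices to treat $q=\frac{2(n+1)}{n-1}$, for which $\sigma(q)=1/q$. Let $f$ be in the range of the spectral projection, with $\|f\|=1$. We apply the space-time estimate to a stationary function, a device due to Duyckaerts (see \cite[Proposition 5.1]{BM}).

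Take $w=e^{-it\lambda^2/2}f$, for which $\|g\|\lesssim\lambda$. Put $\Lambda=\lambda^{n+1}$ and $h_Q=\chi(D/\Lambda)\psi_Qf$. By \eqref{loc}, the numbers $A_Q=\|e^{it(|D|^2-\lambda^2)/2}h_Q\|_{V^r([0,1/\lambda])}$ satisfy $\sum A_Q^2\lesssim\Lambda^{2\ep}$.

For $\mu=2,4,8,\dots$, let $h_{Q,\mu}$ be the part of $h_Q$ with frequencies in $\lambda\mu\le\big||\xi|^2-\lambda^2\big|<2\lambda\mu$. Let $h_{Q,1}$ be the remaining part. Dividing $[0,1/\lambda]$ into $\mu$ equal intervals, we find
\[
\|h_{Q,\mu}\|\lesssim\big\|\big(e^{i(|D|^2-\lambda^2)/(2\lambda\mu)}-1\big)h_Q\big\|\le\mu^{-1/r}A_Q\quad(\mu\ge2),\qquad\|h_{Q,1}\|\le A_Q.
\]
Moreover $\|h_{Q,\mu}\|_{L^q}\lesssim\lambda^{1/q}\mu^{1/2}\|h_{Q,\mu}\|$. This follows from the Stein--Tomas theorem if $\mu\le\lambda/4$, and from Bernstein's inequality otherwise. Only $\mu\lesssim\Lambda^2$ occurs, so $\|h_Q\|_{L^q}\lesssim\lambda^{1/q}\Lambda^{1-2/r}A_Q$. Summing over $Q$ as above,
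\[
\|f\|_{L^q}\lesssim\lambda^{1/q}\Lambda^{1-2/r+\ep}+\Lambda^{-1/(n+1)}\|f\|_{H^1}.
\]
The last term is $O(1)$. It remains to take $r$ close to $2$ and $\ep$ small. \hfill$\Box$

\section{A multiplier method for hard spheres}\label{sec:hard}

We remove the constraints one at a time. For a set $G$ of pairs $i<j$, let
\[
\Omega_G=\{x\in\R^{dN}:\ |x_{ij}|>r_{ij}\text{ for }(i,j)\in G\},\qquad x_{ij}=x_i-x_j,
\]
and let $H_G$ be the corresponding operator. In the mass metric, the components of $D$ are $D_k=-im_k^{-1}\nabla_{x_k}$. We put $D_{ij}=D_i-D_j$. The multiplier in the next lemma is of the type introduced by Lavine \cite{Lav} for repulsive potentials; see \cite{Den} for related estimates for classical hard spheres.

\begin{lemma}\label{lem:geom}
Let $d\ge3$. The set $\Omega_G$ satisfies Assumption \ref{ass}, and its dilates $\lambda\Omega_G$, $\lambda\ge1$, are of type II with a uniform constant. For every pair $i<j$, in $G$ or not, and every $C_0>0$, the solutions on $\lambda\Omega_G$ satisfy
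\begin{equation}\label{morN}
\int_\R\int_{|x_{ij}|\le C_0\lambda}\big(\lambda^{-1}|D_{ij}v|^2+\lambda^{-3}|v|^2\big)dx\,dt\lesssim\|v(0)\|\,\|\nabla v(0)\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi(y)=(1+|y|^2)^{1/2}$ on $\R^d$, $F=\sum_{k<l}m_km_l\phi(x_{kl})$ and $Z=\nabla F$. Then $Z_i=\sum_lm_l\nabla\phi(x_i-x_l)$ is bounded with all its derivatives. Since $\phi$ is convex,
\[
x_{ij}\cdot(Z_i-Z_j)=\sum_lm_l\,x_{ij}\cdot\big(\nabla\phi(x_i-x_l)-\nabla\phi(x_j-x_l)\big)\ge m_j\frac{|x_{ij}|^2}{\phi(x_{ij})}.
\]
Hence $Z\cdot\nu\gtrsim1$ on every cylinder $\{|x_{ij}|=r_{ij}\}$. At $x_0\in\partial\Omega_G$, take the last coordinate axis along $Z(x_0)$. By the implicit function theorem, each cylinder passing close to $x_0$ is there the graph of a concave function with uniformly bounded first and second derivatives. This proves Assumption \ref{ass}. It also gives $\Dom(H_G)\subset H^2$, by Lemma \ref{lem:H2}.

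Now apply \eqref{id4} on $\Omega_G$ with $Y=Z$. We have $\nabla^2\phi\ge\phi^{-3}$ and
\[
-\Delta^2\phi=(d-1)(d-3)\phi^{-3}+6(d-3)\phi^{-5}+15\phi^{-7}>0.
\]
So every term on the right of \eqref{id4} is nonnegative. Since $|\ip{Z\cdot Dv,v}|\lesssim\|v(0)\|\,\|\nabla v(0)\|$, we obtain \eqref{typeII} and \eqref{morN} for $\lambda=1$. The general case follows by scaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
We prove by induction on $\#G$ that, for all $r>2$ and $\ep>0$,
\begin{equation}\label{goal}
\|e^{-itH_G}f\|_{V(\R)}\lesssim\|(1+H_G)^\ep f\|.
\end{equation}
This contains (1), and it implies (2) by \eqref{V4}. The case $G=\emptyset$ is trivial.

\smallskip
{\it Step 1: reduction to one frequency.} Let $E$ be the orthogonal complement of $\{x:x_{ij}=0\text{ for }(i,j)\in G\}$. Then $\Omega_G=\Omega'\times E^\perp$ and $e^{-it\Delta/2}e^{-itH_G}=W(t)\otimes1$. Let $H'$ be the operator on $\Omega'$. It suffices to show that $\|W(t)f'\|_{V^r(\R)}\lesssim\lambda^\ep$ when $\|f'\|=1$ and the spectral support of $f'$ for $\sqrt{2H'}$ lies in $[\lambda/2,\lambda]$, $\lambda=2,4,\dots$, or in $[0,1]$, $\lambda=1$. Indeed, this bound extends to $L^2(E^\perp)$-valued functions by Minkowski's inequality, and one can then sum over $\lambda$.

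We may therefore take $u=e^{-itH_G}(f'\otimes f'')$, where $\|f''\|=1$ and $f''$ has frequencies in the unit ball. By Lemma \ref{lem:off} on dyadic annuli, the frequencies $|\xi|\ge4\lambda$ of $u$ contribute $O(1)$ to $\|u\|_{V(\R)}$.

\smallskip
{\it Step 2: bounded $\lambda$.} Let $\|h\|=1$, with frequencies in $|\xi|\le4\lambda\lesssim1$. By \eqref{morN} for $G=\emptyset$ and the trace theorem in the variables $x_{ij}$, the function $e^{it\Delta/2}h$ is $O(1)$ in $L^2(\R\times\partial\Omega_G)$. By \eqref{id1}, the increment of $\ip{e^{-it\Delta/2}u,h}$ over an interval $J$ is thus $O(\|\partial_\nu u\|_{\Sigma(J)})$. With \eqref{typeII}, this gives $\|u\|_{V(\R)}\lesssim1$.

\smallskip
{\it Step 3: large $\lambda$.} Lemma \ref{lem:off} also handles $|\xi|\le\lambda/4$. On the remaining frequencies, $\sum_{(i,j)\in G}|\xi_i-\xi_j|^2\gtrsim\lambda^2$. We dilate by $\lambda$, so that $u$ becomes a solution on $\lambda\Omega_G$ with $\|u(0)\|_{H^1}\lesssim1$. By \eqref{V1}, it is enough to prove
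\begin{equation}\label{goal2}
\|P\chi(D)u\|_{V(\R)}\lesssim\lambda^\ep
\end{equation}
when $P$ is a component of $D_{ij}$ with $(i,j)\in G$.

Let $\psi=\psi_0(x_{ij}/\lambda)$, where $\psi_0\in C_0^\infty(\R^d)$ equals $1$ near $\{|y|\le r_{ij}\}$. Put $G'=G\setminus\{(i,j)\}$. Then $w_1=\psi u$ is regular on $\lambda\Omega_G$, with source $g=\frac12[\Delta,\psi]u$. The function $w_2=(1-\psi)u$ is regular on $\lambda\Omega_{G'}$, with source $-g$. The commutator $[\Delta,\psi]$ involves only the derivatives $D_{ij}$. So \eqref{morN}, applied to the solutions $u$ and $Ru$, gives
\begin{equation}\label{gN}
\lambda\|g\|^2_{L^2_{t,x}}+\lambda\|[\Delta,\psi]Ru\|^2_{L^2_{t,x}}+\lambda^{-1}\|Pw_1\|^2_{L^2_{t,x}}\lesssim1.
\end{equation}
Let $R'$ be the resolvent on $\lambda\Omega_{G'}$. We have
\[
Rw_1=\psi Ru+R[\Delta,\psi]Ru,\qquad R'w_2=(1-\psi)Ru-R'[\Delta,\psi]Ru.
\]
Hence \eqref{trace}, \eqref{gN} and Lemma \ref{lem:energy} show that $\cN_\R(w_1)+\cN_\R(w_2)\lesssim1$, each term being computed in its own domain.

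Let $v$ be a solution on $\lambda\Omega_{G'}$. By \eqref{id2}, Lemma \ref{lem:energy} and \eqref{morN}, the increment of $\ip{Pw_2,v}$ over any interval $J$ is at most
\[
C\big(\|\partial_\nu u\|_{\Sigma(J)}+\lambda^{1/2}\|g\|_{L^2(J;L^2)}\big)\|v(0)\|_{H^1}.
\]
Thus $[Pw_2]_\R\lesssim1$. After scaling, the induction hypothesis gives $B(\lambda\Omega_{G'},\R)\lesssim\lambda^\ep$. So \eqref{p1} proves \eqref{goal2} for $w_2$.

For $w_1$, cut $\R$ into intervals $J$ of length $\lambda$. After scaling, \eqref{loc} with $\Lambda=\lambda$ and Lemma \ref{lem:space} give $B(\lambda\Omega_G,J)\lesssim\lambda^\ep$. We apply \eqref{p1} and \eqref{p2}, with $s\in J$ minimizing $\|Pw_1(s)\|$, and get
\[
\|P\chi(D)w_1\|_{V(J)}\lesssim\lambda^\ep\big(\lambda^{-1/2}\|Pw_1\|_{L^2(J;L^2)}+\lambda^{1/2}\|g\|_{L^2(J;L^2)}+\cN_J(w_1)\big).
\]
By \eqref{gN} and $\cN_\R(w_1)\lesssim1$, the squares of the parentheses have bounded sum. So \eqref{V2} proves \eqref{goal2} for $w_1$, and \eqref{goal} follows.
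\end{proof}

\appendix

\section{Integrations by parts}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:id}]
Let $w,v\in H^2\cap H^1_0(\Omega_t)$. Their gradients are normal on the boundary. For a bounded Lipschitz real vector field $Y$, the divergence theorem thus gives Rellich's identity
\begin{align*}
\int_{\Omega_t}(\Delta w\,Y\cdot\nabla\bar v+Y\cdot\nabla w\,\Delta\bar v)={}&-\int_{\partial\Omega_t}(Y\cdot\nu)\,\partial_\nu w\,\overline{\partial_\nu v}\,dS\\
&+\int_{\Omega_t}\Big(\dv Y\,\nabla w\cdot\nabla\bar v-\sum_{j,k}(\partial_jY_k+\partial_kY_j)\partial_jw\,\partial_k\bar v\Big).
\end{align*}
Take $Y=e_n$ for type I and $Y=Z$ for type II. With $w=v=Rh$, we get the second bound in \eqref{trace}. The first follows by integrating $\dv(|h|^2Y)$.

Formula \eqref{id1} is Green's formula. Since $\partial_tw=\frac i2\Delta w-ig$ in $\Omega_t$,
\[
\frac d{dt}\ip{Pw,v}=-\frac12\int_{\Omega_t}(\Delta w\,\xi\cdot\nabla\bar v+\xi\cdot\nabla w\,\Delta\bar v)-i\ip{g,Pv},
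\]
and Rellich's identity gives \eqref{id2}. In the same way, the left hand side of \eqref{id4} equals
\[
\re\ip{\partial_tY\cdot Dv,v}-\re\int_{\Omega_t}\Delta v\,\big(Y\cdot\nabla\bar v+\tfrac12\bar v\dv Y\big),
\]
which gives \eqref{id4}. None of these computations uses \eqref{typeII}.

For type II, both sides of \eqref{id3} vanish. For a smooth moving epigraph, \eqref{id3} is Hadamard's variational formula. A Galilean transformation reduces it to $\xi=0$. For fixed $h\in C_0^\infty(\R^n)$, let $k=R_{0,\theta}(t)h$. Then $(\theta^2-\Delta)\partial_tk=0$ in $\Omega_t$, and $\partial_tk=-c\,\partial_\nu k$ on $\partial\Omega_t$. By Green's formula,
\[
\frac d{dt}\ip{R_{0,\theta}(t)h,h}=\int_{\Omega_t}\partial_tk\,\overline{(\theta^2-\Delta)k}\,dx=-\int_{\partial\Omega_t}c\,|\partial_\nu k|^2dS.
\]
This extends to $h\in L^2(\R^n)$ by \eqref{trace}. When $h$ is replaced by $v(t)$, there is the additional term $2\re\ip{R_{0,\theta}v,\frac i2\Delta v}$, which is zero.
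\end{proof}

The following is a case of $H^2$ regularity under an outer ball condition \cite{Ado}. We include the argument since our domains are unbounded.

\begin{lemma}\label{lem:H2}
If Assumption \ref{ass} holds with uniformly bounded $\nabla^2\varphi_j$, then $\Dom(H)\subset H^2(\Omega)$.
\end{lemma}

\begin{proof}
Multiplying $\max\varphi_j$ by a nonnegative cutoff gives a Lipschitz function $\Phi$ on $\R^{n-1}$ with $\nabla^2\Phi\ge-C$. By a partition of unity, it suffices to prove $\|Rh\|_{H^2}\lesssim\|h\|$ on $\{x_n>\Phi\}$, with a uniform constant. If $\Phi$ is smooth, then $w=Rh$ satisfies
\[
\int|\Delta w|^2dx=\int|\nabla^2w|^2dx+\int\kappa\,|\partial_\nu w|^2dS,
\]
where $\kappa\ge-C$ is the sum of the principal curvatures \cite[Section 3.1]{Gris}. The bound follows from \eqref{trace}. In general we mollify $\Phi$, which preserves the hypotheses, and pass to the limit as in the proof of Corollary \ref{cor:static}.
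\end{proof}

\end{document}
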